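\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\im}{im}
\title[Serre's problem for Schubert varieties]{Serre's problem and the Grothendieck group\\ of a Schubert variety}
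\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We solve the stable form of Serre's problem for Schubert singularities. Over any regular ring $R$, a Kazhdan--Lusztig variety has the same Grothendieck group of vector bundles as $R$, and its negative $K$-groups vanish. This holds in every finite type, for unions, and for opposite Schubert varieties in the cells of any Kac--Moody flag variety. In particular, projective modules over determinantal rings are stably free over every field and over $\Z$. Projective Schubert varieties behave differently. In characteristic zero, the groups $K_i$ with $i\le0$ of the Schubert divisor in $\Gr(a,a+b)$ are all finitely generated exactly when $1/a+1/b>1/2$. The complex Schubert divisor in $\Gr(4,8)$ has an uncountable Grothendieck group, and every negative degree carries a nonzero $K$-group of some Schubert variety. A type~B family shows that stable freeness cannot be improved to freeness in any positive characteristic.
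\end{abstract}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{A survey of the geometry behind the problem}

This section describes the question and three examples. The later proofs do not use it, and the precise statements begin in Section~\ref{sec:intro}.

\subsection{From divisors to vector bundles}
Near any point, a Schubert variety is the product of an affine space and a transverse slice, called a Kazhdan--Lusztig variety. The slice is an affine cone. Its class group describes the reflexive modules of rank one, and it is often nonzero. We study the projective modules, in all ranks.

On an affine space they are free, by the Quillen--Suslin solution of Serre's problem. A singular complex cone is still contractible, so topology gives no obstruction to freeness. Algebraic obstructions do exist. The first is the group $K_0$, which equals $\Z$ exactly when every projective module becomes free after a free summand is added.

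\subsection{Three model calculations}
\begin{example}[A node]
On $xt=zw$, forget the coordinate $t$ and compactify in that direction. The result is the blow-up of $\A^3$ along the pair of lines $x=zw=0$. Its Grothendieck group is built from those of $\A^3$ and of the two lines. Both are $\Z$, and one deduces that the node has $K_0=\Z$.
\end{example}

\begin{example}[A cone with nontrivial bundles]
For $xt=z^2+w^3$ over $\C$, the same construction blows up a cuspidal curve, whose Picard group is $(\C,+)$. Lemma~\ref{lem:knorrer} gives $K_0=\Z\oplus\C$. This cone is Gorenstein with rational singularities, so those properties do not force stable freeness.
\end{example}

\begin{example}[A hyperplane section]
The Schubert divisor in $\Gr(4,8)$ is a union of $69$ cells. It is also a degeneration of smooth hyperplane sections, which have odd cohomology. The odd cohomology disappears in the limit, but the corresponding Hochschild homology persists. It contributes a vector group to $K_0$, much as an elliptic curve leaves an additive Picard group when it degenerates to a cuspidal cubic.
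\end{example}

\subsection{The descent and reading routes}
The first example is typical. In Bott--Samelson coordinates, forgetting the last variable maps a union of slices onto a smaller object of the same kind, once the fibres are compactified. Each fibre is a point or a projective line, and the lines again lie over a union of slices. An induction on unions therefore never meets the cusp of the second example.

Sections~\ref{sec:line}--\ref{sec:consequences} contain this argument. Section~\ref{sec:global} treats projective varieties, and Section~\ref{sec:typeB} constructs nonfree modules. These three parts are logically independent.

\section{Introduction}\label{sec:intro}

Let $G$ be a split reductive group with opposite Borel subgroups $B,B^-$ and Weyl group $W$. Write $C_u=BuB/B$ and $C^u=B^-uB/B$. The Schubert variety $X_w$ is the union of the $C_u$ with $u\le w$, and its slice at $v\le w$ is $N_{v,w}=X_w\cap C^v$. These objects are defined over $\Z$.

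Dou recently proved the Woo--Yong conjecture by showing that local divisor classes in type~A are detected at the generic points of the singular locus \cite{Dou26}. We ask the next question about modules on these singularities: which vector bundles do the slices and the Schubert varieties carry?

Throughout, $K_i$ is the nonconnective $K$-theory of perfect complexes \cite{TT90}. For our schemes, $K_0$ is the Grothendieck group of vector bundles. Regular rings are commutative and Noetherian, and projective modules are finitely generated.

\subsection{Stable freeness in all types}
We also allow $G$ to be a split Kac--Moody group. The cell $C_v$ is still an affine space of dimension $\ell(v)$. For an upper set $I$ in the Bruhat order, put
\[
 M_v(I)=C_v\cap\bigcup_{u\in I}C^u .
\]
This is a closed subset of $\A^{\ell(v)}_\Z$, and it is nonempty exactly when $v\in I$. Let $M_v(I)_R$ be its preimage in $\A^{\ell(v)}_R$, with the reduced structure. In finite type, translation by the longest element $w_0$ identifies $N_{v,w}$ with $M_{w_0v}(\{u\ge w_0w\})$. General upper sets then give all unions of slices with a common vertex.

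\begin{theorem}[Stable Serre problem]\label{thm:A}
Let $G$ be a split reductive or Kac--Moody group, let $I\subseteq W$ be an upper set, and let $v\in I$. For every regular ring $R$,
\[
 K_0(R)\xrightarrow{\ \sim\ }K_0(M_v(I)_R),
 \qquad K_i(M_v(I)_R)=0\quad(i<0).
\]
In particular, over a field or over $\Z$, every projective module on a finite-type Kazhdan--Lusztig variety is stably free.
\end{theorem}

For rings, the groups $K_i$ with $i\le0$ ignore nilpotents. The conclusion therefore holds for every scheme structure on the same closed set. Recall that a ring $A$ is \emph{$K_0$-regular} if $K_0(A)=K_0(A[x_1,\ldots,x_m])$ for all $m$.

\begin{corollary}\label{cor:A}
Let $R$ be a regular ring.
\begin{enumerate}
\item If $A$ is a generic, symmetric, or alternating determinantal ring over $R$, or the coordinate ring of a matrix Schubert variety over $R$, then $K_0(A)=K_0(R)$ and $K_i(A)=0$ for $i<0$.
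\item For $G$ reductive, every affine open subscheme of a reduced union of Schubert varieties in $(G/P)_R$ is $K_0$-regular.
\end{enumerate}
\end{corollary}

\subsection{Projective Schubert varieties}
The Grothendieck group of coherent sheaves on a Schubert variety is free, with one generator for each cell. Theorem~\ref{thm:A} suggests the same answer for vector bundles. This fails already for hypersurfaces in Grassmannians, and the failure has an exact threshold.

\begin{theorem}[The Dynkin threshold]\label{thm:B}
Let $k$ be a field of characteristic zero, let $n=a+b$ with $a,b\ge1$, and let $X$ be the Schubert divisor in $\Gr(a,n)$ over $k$. Put $c=\binom na-1$.
\begin{enumerate}
\item If $ab<2n$, then $K_0(X)\simeq\Z^c$ and $K_i(X)=0$ for $i<0$.
\item If $ab=2n$, then $K_0(X)\simeq\Z^c\oplus k^g$ for an integer $g\ge1$, and $K_i(X)=0$ for $i<0$.
\item If $ab>2n$, then $K_{2n-ab}(X)\simeq k$, and $K_i(X)=0$ for $i<2n-ab$.
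\end{enumerate}
\end{theorem}

The three cases are those in which the diagram $T_{2,a,b}$ has finite, affine, and indefinite type. The affine cases are $\Gr(4,8)$ and $\Gr(3,9)\simeq\Gr(6,9)$.

\begin{corollary}\label{cor:B}
There are complex Schubert varieties with uncountable $K_0$. For each $j\ge1$, there are complex Schubert varieties with uncountable $K_{-j}$. Both occur in Grassmannians and in complete flag varieties of type~A. If $ab\ge2n$, the variety $X$ of Theorem~\ref{thm:B} has no tilting complex.
\end{corollary}

\subsection{Freeness in positive characteristic}
The word ``stably'' cannot be removed from Theorem~\ref{thm:A}.

\begin{theorem}[A type B family]\label{thm:C}
Let $k$ be a field, let $r\ge2$, and put
\[
 A=k[x_1,\ldots,x_r,y_1,\ldots,y_r,z]/(x_1y_1+\cdots+x_ry_r-z^2).
\]
This is the coordinate ring of a Kazhdan--Lusztig variety of type $B_{r+1}$. The kernel of $(1+z,x_1,\ldots,x_r):A^{r+1}\to A$ is stably free of rank $r$. It is free if and only if $r!\ne0$ in $k$.
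\end{theorem}

\subsection{Relation to earlier work}
Serre's problem was solved by Quillen and Suslin \cite{Qui76,Sus76}, and for normal affine toric varieties by Gubeladze \cite{Gub88}. For cones over smooth projective varieties in characteristic zero, $K_0$ is expressed through twisted Hodge cohomology in \cite{CHWW13}. A general Schubert slice is not toric and has nonisolated singularities. Theorem~\ref{thm:C} shows that Gubeladze's freeness conclusion does not extend to all slices.

The proof of Theorem~\ref{thm:A} combines several known ideas. Compactifying one variable is the method of Horrocks \cite{Hor64}, which also underlies Gubeladze's pyramidal descent. The Bruhat recursion is the one Knutson used for Gr\"obner degenerations \cite{Knu08}. The product chart is a form of \cite[Lemma~2.1]{KWY13}, and it plays the role of the first-difference localization in \cite{Dou26}. Tilting bundles for maps with one-dimensional fibres come from Van den Bergh \cite{VdB04}. Our contribution is the criterion of Proposition~\ref{prop:descent}. Its inductive hypothesis supplies the seminormality needed at the next step, so no Frobenius splitting or vanishing theorem for Schubert varieties is required.

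Gubeladze found projective toric varieties with uncountable $K_0$ \cite{Gub04}. Theorem~\ref{thm:B} uses the comparison with cyclic homology from \cite{CHSW08,CHW08}, and Snow's form of Bott's theorem \cite{Sno86}. Hodge numbers of \emph{smooth} hyperplane sections of Grassmannians are studied in \cite{BFM21,GLLX25}. The latter paper finds the same Dynkin threshold for the Hodge--Tate property, also through core partitions. We apply a calculation of that kind to the cotangent complex of the singular section.

The factorial in Theorem~\ref{thm:C} comes from Suslin's work on unimodular rows \cite{Sus77,Sus82}. The obstruction is a variant of the one used for universal rows there and in \cite{ST75}. Nonvanishing of $SK_1$ for a quadric cone goes back to Srinivas \cite{Sri87}.

\section{Closed subschemes of a projective line}\label{sec:line}

In this section $S$ is a reduced Noetherian ring, and $Y\subseteq\PP^1_S$ is a reduced closed subscheme satisfying
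\begin{equation}\label{eq:fibres}
 \text{the support of each fibre of $Y\to\Spec S$ is one rational point or the whole line.}
\end{equation}
Let $Z\subseteq\Spec S$ be the reduced closed locus where the fibre is the whole line.

\begin{lemma}[Functions]\label{lem:stein}
If $K_0(S)\to K_0(S[x])$ is surjective, then $\Gamma(Y,\OO_Y)=S$.
\end{lemma}
\begin{proof}
Taking determinants shows that $\Pic S\to\Pic S[x]$ is surjective. By the Traverso--Swan theorem, $S$ is seminormal: if $p^3=q^2$ in $S$, then $p=f_0^2$ and $q=f_0^3$ for some $f_0\in S$ \cite{Swa80}.

The ring $S'=\Gamma(Y,\OO_Y)$ is reduced and finite over $S$. It contains $S$, because $S$ is reduced and all fibres are nonempty. The map $Y\to\Spec S'$ is surjective. Each fibre of $Y\to\Spec S$ is connected and has a rational point. Hence $\Spec S'\to\Spec S$ is bijective with trivial residue field extensions; that is, $S\subseteq S'$ is subintegral.

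A proper subintegral extension contains an element $f\notin S$ with $f^2,f^3\in S$ \cite[Section~2]{Swa80}. Given such an $f$, choose $f_0\in S$ with the same square and cube. Then $(f-f_0)^3=0$, so $f=f_0$, a contradiction.
\end{proof}

\begin{lemma}[Generators]\label{lem:generate}
Suppose that $\Gamma(Y,\OO_Y)=S$. Let $R\to S$ be a ring map such that $K_0(R)$ surjects onto both $K_0(S)$ and $K_0(Z)$. Then $[\OO_Y]$ and $[\OO_Y(1)]$ generate $K_0(Y)$ as a $K_0(R)$-module.
\end{lemma}
\begin{proof}
Put $T=\OO_Y\oplus\OO_Y(1)$ and $\Lambda=\End(T)$, a finite $S$-algebra. Cohomology on $\PP^1_S$ vanishes above degree one. Thus $H^1(Y,\OO_Y(m))$ is a quotient of $H^1(\PP^1_S,\OO(m))$, which is zero for $m\ge-1$. It follows that $\Ext^{>0}(T,T)=0$.

If $R\Hom(T,\mathcal F)=0$ for a quasi-coherent complex $\mathcal F$, then its direct image on $\PP^1_S$ is orthogonal to $\OO$ and $\OO(1)$, so $\mathcal F=0$. Thus $T$ is a tilting bundle. The functor $R\Hom(T,-)$ identifies perfect complexes on $Y$ with perfect complexes of right $\Lambda$-modules \cite{BV03}, and $K_0(Y)=K_0(\Lambda)$.

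Let $e\in\Lambda$ be the projection onto $\OO_Y$. Then $e\Lambda e=S$ and $\Lambda/\Lambda e\Lambda=S/J$, where $J$ is generated by the composites $\OO_Y(1)\to\OO_Y\to\OO_Y(1)$. Over a point of $Z$, each such composite vanishes on the fibre. If $\mathfrak p\notin Z$, then $Y\otimes S_{\mathfrak p}$ is finite over a local ring. The bundle $\OO(1)$ is trivial on it, so $J_{\mathfrak p}=S_{\mathfrak p}$. Hence $V(J)=Z$ as sets, and $K_0(S/J)=K_0(Z)$.

Write $\overline P=P/Pe\Lambda$ for a projective $\Lambda$-module $P$. The induced map $K_0(\Lambda)\to K_0(Z)$ sends $[\OO_Y(1)]$ to $1$. After subtracting a $K_0(R)$-multiple of this class, we need only consider a class $[P]-[Q]$ in the kernel. Adding a free module to both $P$ and $Q$, we may assume that $\overline P\simeq\overline Q$.

Lift this isomorphism to a map $P\to Q$, and extend it to a surjection $P\oplus(e\Lambda)^m\to Q$. Its kernel $L$ is projective and satisfies $\overline L=0$. So $L$ is a quotient, and hence a summand, of a finite sum of copies of $e\Lambda$. Such a summand corresponds to the pullback of a projective $S$-module. Therefore $[P]-[Q]=[L]-m[e\Lambda]$ comes from $K_0(S)$, and thus from $K_0(R)$.
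\end{proof}

Let $t$ be the coordinate on $\PP^1$. Put $Y_0=Y\cap\{t\ne\infty\}$ and $Y_\infty=Y\cap\{t\ne0\}$.

\begin{proposition}[Descent criterion]\label{prop:descent}
Let $R\to S$ be a ring map. If $K_0(R)$ surjects onto
\[
 K_0(S[x]),\qquad K_0(Z),\qquad K_0(Y_0\cap Y_\infty),
\]
then it surjects onto $K_0(Y_0)$.
\end{proposition}
\begin{proof}
The first hypothesis implies that $K_0(R)\to K_0(S)$ and $K_0(S)\to K_0(S[x])$ are surjective. Lemmas~\ref{lem:stein} and~\ref{lem:generate} therefore apply.

Let $\xi\in K_0(Y_0)$. Choose $\gamma\in K_0(R)$ with the same image in $K_0(Y_0\cap Y_\infty)$. By the Mayer--Vietoris sequence \cite[Theorem~8.1]{TT90}, there is a class on $Y$ that restricts to $\xi$ on $Y_0$ and to $\gamma$ on $Y_\infty$. This class is a $K_0(R)$-combination of $[\OO_Y]$ and $[\OO_Y(1)]$. Both bundles are trivial on $Y_0$.
\end{proof}

\section{Stable freeness for Schubert slices}\label{sec:slices}

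\subsection{Coordinates and conventions}
The flag variety does not depend on the central torus or the isogeny type, so take $G$ simply connected. For a simple root $\alpha$ with reflection $s$, normalize the root subgroups and the representative $\dot s$ so that
\begin{equation}\label{eq:sl2}
 x_\alpha(t)\dot sB=x_{-\alpha}(t^{-1})B\qquad(t\ne0).
\end{equation}
For a reduced word $v=s_1\cdots s_l$, put
\[
 g_v(z)=x_{\alpha_1}(z_1)\dot s_1\cdots x_{\alpha_l}(z_l)\dot s_l .
\]
The map $z\mapsto g_v(z)B$ identifies $\A^l$ with $C_v$. Over any field $\kappa$, the Birkhoff decomposition defines $\delta(g)\in W$ by $g\in B^-\delta(g)B$. This element is unchanged by field extension, and
\[
 M_v(I)=\{z\in\A^l_\Z:\delta(g_v(z))\in I\}.
\]

We use three standard facts. For reductive groups see \cite[Part~II]{Jan03}. For Kac--Moody groups see \cite[Chapters~7--8]{Mar18} and \cite[Section~3]{Rou16}. In that case $U^-$ denotes the pro-unipotent group scheme over $\Z$, and $G(\kappa)$ is completed along the negative roots.

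\begin{enumerate}
\item[(G1)] Let $g\in G(\kappa)$ and $u=\delta(g)$. The function on $\PP^1(\kappa)$ given by $t\mapsto\delta(gx_\alpha(t)\dot s)$ and $\infty\mapsto u$ takes values in $\{u,us\}$. It takes the longer value exactly once.
\item[(G2)] One has $B^-uB\subseteq uB^-B\subseteq\bigcup_{u'\le u}B^-u'B$. The condition $g_v(z)\in uB^-B$ is the nonvanishing of an integer polynomial in $z$, namely an extremal Pl\"ucker coordinate.
\item[(G3)] Let $U_1$ and $U_2$ be the subgroups of $U^-$ attached to the negative roots $\beta$ with $v\beta<0$ and $v\beta>0$, respectively. Multiplication $U_1\times U_2\to U^-$ is an isomorphism of $\Z$-schemes. So is the map $\A^l\to U_2$ given by $z\mapsto n(z)=\dot v^{-1}g_v(z)$.
\end{enumerate}

By (G2), the complement of $M_v(I)$ is the union of the open sets $\{z:g_v(z)\in uB^-B\}$ with $u\notin I$. Thus $M_v(I)$ is closed. By (G1), $\delta(g_v(z))\le v$, with equality at $z=0$. So $M_v(I)$ is empty if $v\notin I$, and it contains the zero section if $v\in I$.

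\subsection{Forgetting the last coordinate}
Let $vs>v$, so that $g_{vs}(z,t)=g_v(z)x_\alpha(t)\dot s$. For an upper set $I$, define
\[
 I^+=\{u:\max(u,us)\in I\},\qquad I^-=\{u:\min(u,us)\in I\}.
\]
Both are upper sets, by the lifting property of Bruhat order \cite[Proposition~2.2.7]{BB05}. Put
\[
 Y=M_{vs}(I)\ \cup\ \bigl(M_v(I)\times\{\infty\}\bigr)\ \subseteq\ \A^l_\Z\times\PP^1 .
\]

\begin{lemma}\label{lem:geometry}
The subset $Y$ is closed and has the following properties.
\begin{enumerate}
\item Its image in $\A^l_\Z$ is $M_v(I^+)$. The fibre is the whole line over $M_v(I^-)$, and one rational point over the rest of the image.
\item Put $\tau=t^{-1}$. An automorphism of $\A^l_{\Z[\tau]}$ over $\Z[\tau]$ carries $Y\cap\{t\ne0\}$ onto $M_v(I)\times\A^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The fibre over $z$ is the set where the function of (G1), for $g=g_v(z)$, has its value in $I$. This is the whole line if the shorter value lies in $I$. It is a single point if only the longer value lies in $I$, and it is empty otherwise. The description holds over the residue field of $z$ and over all its extensions, which proves (1).

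By (G3), $z\mapsto U_1n(z)$ identifies $\A^l$ with $U_1\backslash U^-$. Right translation by $x_{-\alpha}(\tau)$ therefore defines an automorphism $\varphi_\tau$ of $\A^l_{\Z[\tau]}$, with inverse $\varphi_{-\tau}$. It satisfies
\[
 n(z)x_{-\alpha}(\tau)\in U_1\,n(\varphi_\tau z).
\]
Multiply on the left by $\dot v$. Since $\dot vU_1\dot v^{-1}\subseteq U^-$, we obtain
\[
 \delta\bigl(g_v(z)x_{-\alpha}(\tau)\bigr)=\delta\bigl(g_v(\varphi_\tau z)\bigr).
\]
The left side lies in $I$ exactly when $(z,\tau^{-1})\in Y$. For $\tau\ne0$ this follows from \eqref{eq:sl2}, and for $\tau=0$ it is the definition of $Y$. This proves (2). Finally, $Y$ is closed because it is closed in both charts.
\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
We first show that $K_0(R)\to K_0(M_v(I)_R)$ is surjective. Induct on $\ell(v)$, for all upper sets $I$ and all regular rings $R$ at once. In length zero the scheme is $\Spec R$ or is empty.

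Assume the statement for $v$, and let $vs>v$. Pull the set $Y$ of Lemma~\ref{lem:geometry} back to $R$ and give it the reduced structure. By that lemma, it satisfies \eqref{eq:fibres}, with
\begin{align*}
 \Spec S&=M_v(I^+)_R,& Z&=M_v(I^-)_R,\\
 Y_0&=M_{vs}(I)_R,& Y_0\cap Y_\infty&\simeq M_v(I)_{R[\tau^{\pm1}]}.
\end{align*}
Also $\Spec S[x]=M_v(I^+)_{R[x]}$. The rings $R[x]$ and $R[\tau^{\pm1}]$ are regular and have the same $K_0$ as $R$ \cite[Chapter~XII]{Bas68}. The inductive hypothesis thus gives all three assumptions of Proposition~\ref{prop:descent}, and the statement for $vs$ follows.

When $v\in I$, restriction to the zero section shows that the map is also injective.

For the negative groups, write $M_v(I)_R=\Spec A$. By Bass's definition, $K_{-j}(A)$ is a natural quotient of $K_0(A[x_1^{\pm1},\ldots,x_j^{\pm1}])$. Apply the surjectivity just proved to the regular ring $R[x_1^{\pm1},\ldots,x_j^{\pm1}]$. It shows that $K_{-j}(R)\to K_{-j}(A)$ is surjective. The source is zero because $R$ is regular.
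\end{proof}

\section{Determinantal rings and local regularity}\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:A}]
The opposite big cells of the ordinary, Lagrangian, and maximal orthogonal Grassmannians are the spaces of generic, symmetric, and alternating matrices. A rank bound cuts out the intersection of this cell with a Schubert variety \cite{LR08}. Such an intersection is the slice $N_{v,w}$ of the inverse image in $G/B$, where $v$ is the longest element of the Weyl group of the Levi subgroup. Matrix Schubert varieties are also slices of type~A Schubert varieties \cite{Ful92}. Since only the underlying closed sets matter, Theorem~\ref{thm:A} gives (1).

For (2), first take $P=B$. A reduced union $X$ of Schubert varieties is covered by the charts
\[
 X\cap vB^-B/B\simeq\A^{\ell(v)}\times(X\cap C^v).
\]
Theorem~\ref{thm:A}, over polynomial rings on $R$, shows that each chart is $K_0$-regular. For reduced rings, $K_0$-regularity passes to localizations and can be checked at the prime ideals \cite[Section~1]{Vor79}. Hence every affine open subscheme of $X$ is $K_0$-regular.

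For general $P$, the map $G/B\to G/P$ is Zariski locally trivial. So $X$ is covered by affine opens $V$ such that some $V\times\A^m$ is open in the inverse image of $X$. The scheme $V$ is a retract of $V\times\A^m$ and is therefore $K_0$-regular. The same locality statement finishes the proof.
\end{proof}

\section{The $K$-theory of projective Schubert varieties}\label{sec:global}

In this section $k$ has characteristic zero. Hochschild homology $HH$ and cyclic homology $HC$ are taken over $\Q$ and indexed homologically.

\subsection{Reduction to cyclic homology}
Let $KH$ be homotopy $K$-theory, and let $HC^{\mathrm{cdh}}$ be the cdh sheafification of $HC$. We use the following results for schemes of finite type over $k$. Both theories send abstract blow-up squares to homotopy cartesian squares. On smooth schemes they agree with $K$ and $HC$, respectively \cite{Hae04,CHSW08}. Moreover, by \cite[Theorem~1.6]{CHW08},
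\begin{equation}\label{eq:chw}
 \pi_i\fib\bigl(K(X)\to KH(X)\bigr)\simeq
 \pi_{i-1}\fib\bigl(HC(X)\to HC^{\mathrm{cdh}}(X)\bigr).
\end{equation}

\begin{proposition}\label{prop:cyclic}
Let $G$ be split reductive, and let $X\subseteq F=G/P$ be a Schubert variety over $k$ with $c$ cells. Then
\[
 K_0(X)\simeq\Z^c\oplus HC_{-1}(X),\qquad K_i(X)\simeq HC_{i-1}(X)\quad(i<0).
\]
\end{proposition}
\begin{proof}
Let $E$ be $KH$ or $HC^{\mathrm{cdh}}$. For $V'\subseteq V$ closed, write $E(V,V')$ for the fibre of restriction. Suppose that $V$ is proper and $V\setminus V'\simeq\A^l$. The closure of the diagonal copy of $\A^l$ in $V\times\PP^l$ maps properly to both factors, and both maps are isomorphisms over $\A^l$. Descent and the projective bundle formula give
\[
 E(V,V')\simeq E(\PP^l,\PP^{l-1})\simeq E(k).
\]
Adding one cell at a time, we see that $E(X)$ and $E(F,X)$ are finite iterated extensions of copies of $E(k)$. In particular they have no negative homotopy groups.

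For $E=KH$, these are extensions of $K(k)$-modules. They split because $K_{-1}(k)=0$. For the same reason, $K(F)=KH(F)\to KH(X)$ has a section. This map factors through $K(X)$. Hence $K_i(X)$ is the direct sum of $KH_i(X)$ and the left side of \eqref{eq:chw}. Here $KH_0(X)=\Z^c$, and $KH_i(X)=0$ for $i<0$.

For $E=HC^{\mathrm{cdh}}$, the vanishing of $\pi_{-1}E(F,X)$ makes $HC_0(F)\to HC_0^{\mathrm{cdh}}(X)$ surjective. This map factors through $HC_0(X)$. Since $HC^{\mathrm{cdh}}_j(X)=0$ for $j<0$, the right side of \eqref{eq:chw} is $HC_{i-1}(X)$ for all $i\le0$.
\end{proof}

\subsection{A bound on twisted forms}
From now on $F=\Gr(a,n)$, with $n=a+b$. It has dimension $ab$ and canonical bundle $\OO(-n)$. Snow's theorem \cite{Sno86} states the following for $m\ge1$. The group $H^q(F,\Omega^p(m))$ is nonzero exactly when the $a\times b$ rectangle contains a partition of $p$ that has no hook of length $m$ and has exactly $q$ hooks of greater length.

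\begin{lemma}\label{lem:hooks}
If $m\ge1$ and $H^j(F,\Omega^p(-m))\ne0$, then $j-p\le mab/n$.
\end{lemma}
\begin{proof}
By Serre duality, $H^{ab-j}(F,\Omega^{ab-p}(m))\ne0$. Snow's theorem gives a partition $\lambda$ in the rectangle with no hook of length $m$ and with exactly $h=j-p$ hooks of length less than $m$. Put
\[
 D=\Z_{\le0}\cup\{\lambda_i+a+1-i:1\le i\le a\}.
\]
The positive part of $D$ consists of $a$ elements of $[1,n]$. The boxes of $\lambda$ correspond to the pairs $x<y$ with $x\notin D$ and $y\in D$, and the hook length is $y-x$. The absence of $m$-hooks means that $D-m\subseteq D$.

In each residue class modulo $m$, take the least integer outside $D$. List these integers as $c_1<\cdots<c_m$. An integer congruent to $c_i$ lies in $D$ exactly when it is less than $c_i$. Counting the pairs with $0<y-x<m$ by their residue classes gives
\[
 h=\sum_{i<i'}\left\lfloor\frac{c_{i'}-c_i}{m}\right\rfloor .
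\]
For fixed $i'$, the remainders of the $c_{i'}-c_i$ with $i<i'$ are distinct and positive. Their sum is therefore at least $\sum_{i<i'}(i'-i)$. Setting $e_i=c_i-i$, we obtain
\[
 mh\le\sum_{i<i'}(e_{i'}-e_i).
\]
Since $1\le c_1$ and $c_m\le n+m$, we have $0\le e_1\le\cdots\le e_m\le n$. Also $\sum_ie_i=ma$, because $D$ has $a$ positive elements.

For $1\le l\le n$, let $N_l=\#\{i:e_i\ge l\}$, so that $\sum_lN_l=ma$. By Cauchy--Schwarz,
\[
 \sum_{i<i'}(e_{i'}-e_i)=\sum_{l=1}^nN_l(m-N_l)
 \le m^2a-\frac{m^2a^2}{n}=\frac{m^2ab}{n}.\qedhere
\]
\end{proof}

\subsection{The lowest Hochschild group}
\begin{proposition}\label{prop:hh}
Let $X_\Q$ be the Schubert divisor in $\Gr(a,n)$ over $\Q$, and put $\nu=2n-ab-1$.
\begin{enumerate}
\item If $ab<2n$, then $HH_i(X_\Q)=0$ for $i<0$.
\item If $ab\ge2n$, then $HH_i(X_\Q)=0$ for $i<\nu$, and $HH_\nu(X_\Q)$ is nonzero and finite-dimensional. It has dimension one if $ab>2n$.
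\end{enumerate}
\end{proposition}
\begin{proof}
Let $L$ be the cotangent complex of $X_\Q$. In characteristic zero,
\[
 HH(X_\Q)\simeq\bigoplus_{i\ge0}\mathcal C_i,\qquad
 \mathcal C_i=R\Gamma(X_\Q,\Lambda^iL)[i],
\]
where the exterior powers are derived \cite{BF08}. The divisor is the zero scheme of one Pl\"ucker coordinate, so $L$ is the cone of $\OO_{X_\Q}(-1)\to\Omega^1_F|_{X_\Q}$. Thus $\Lambda^iL$ has a finite filtration with pieces
\[
 \Omega_F^{i-m}(-m)|_{X_\Q}[m]\qquad(0\le m\le i),
\]
whose last quotient is the piece with $m=i$. Resolve each restriction by multiplication by the Pl\"ucker coordinate. This exhibits $\mathcal C_i$ as an iterated extension of the complexes
\begin{align*}
 \mathcal A_{p,m}&=R\Gamma(F,\Omega^p(-m))[p+2m]&&(p+m=i,\ m\ge0),\\
 \mathcal B_{p,m}&=R\Gamma(F,\Omega^p(-m))[p+2m-1]&&(p+m=i+1,\ m\ge1),
\end{align*}
with last quotient $\mathcal B_{0,i+1}$.

Put $h=j-p$. A nonzero group $H^j(F,\Omega^p(-m))$ contributes to $\mathcal A_{p,m}$ in homological degree $2m-h$, and to $\mathcal B_{p,m}$ in degree $2m-h-1$. For $m=0$ we have $h=0$, since the Grassmannian has only diagonal Hodge numbers. For $m\ge1$, Lemma~\ref{lem:hooks} and the bound $j\le ab$ give
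\[
 h\le\min(mab/n,\ ab).
\]
If $ab<2n$, then $h<2m$ for $m\ge1$. All contributions then have nonnegative degree, which proves (1).

Suppose that $ab\ge2n$. For $1\le m\le n$, we have $2m-h\ge m(2-ab/n)\ge2n-ab$. For $m>n$, we have $2m-h>2n-ab$. Hence every contribution has degree at least $\nu$. Only the finitely many $\mathcal B_{p,m}$ with $m\le n$ can contribute in degree $\nu$. If $ab>2n$, equality forces $m=n$ and $h=ab$, so $p=0$ and $j=ab$. In that case the only contribution in degree $\nu$ is $H^{ab}(F,\OO(-n))=\Q$.

It remains to see that this contribution survives whenever $ab\ge2n$. The fibre of $\mathcal C_{n-1}\to\mathcal B_{0,n}$ is an extension of other pieces, so it has no homology in degree $\nu-1$. Therefore $H_\nu(\mathcal C_{n-1})\to H_\nu(\mathcal B_{0,n})=\Q$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The K\"unneth formula gives $HH(X)\simeq HH(X_\Q)\otimes_\Q HH(k)$. The second factor lies in nonnegative degrees, and $HH_0(k)=k$. Thus the vanishing ranges of Proposition~\ref{prop:hh} hold for $X$. When $ab\ge2n$, we also get $HH_\nu(X)=HH_\nu(X_\Q)\otimes k$.

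The groups $HC_i(X)$ vanish for $i\ll0$. By Connes's periodicity sequence, if $HH_i(X)=0$ for $i<\mu$, then $HC_i(X)=0$ for $i<\mu$ and $HC_\mu(X)=HH_\mu(X)$. Apply this with $\mu=0$ in case (1), and with $\mu=\nu$ in cases (2) and (3). Proposition~\ref{prop:cyclic} gives the stated groups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Use $\Gr(4,8)$ for $K_0$. For $K_{-j}$, use $\Gr(3,9+j)$, where $2n-ab=-j$. The inverse image of $X$ in the complete flag variety is a Schubert variety and an iterated projective bundle over $X$. Its $K$-groups are therefore finite sums of copies of those of $X$.

A tilting complex would identify $K_*(X)$ with the $K$-theory of a finite-dimensional algebra. Such an algebra has finitely generated $K_0$ and no negative $K$-groups, contrary to Theorem~\ref{thm:B}(2) and (3).
\end{proof}

\section{A family of nonfree modules in type B}\label{sec:typeB}

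The Schubert divisor in the split quadric of dimension $2r+1$ is a tangent hyperplane section. In the opposite big cell it is the affine cone $x_1y_1+\cdots+x_ry_r=z^2$. As in Section~\ref{sec:consequences}, this cone is a Kazhdan--Lusztig variety, of type $B_{r+1}$. We compute its $K_1$ and use that group to obstruct freeness.

\subsection{Adding a hyperbolic plane}
\begin{lemma}\label{lem:knorrer}
Let $R$ be a regular domain with $K_0(R)=\Z$, and let $f\in R$ be a nonzero nonunit. Put
\[
 A_r=R[x_1,\ldots,x_r,y_1,\ldots,y_r]/(x_1y_1+\cdots+x_ry_r-f).
\]
For $i=0,1$, pull back from $R/f$ to $A_r/(x_1,\ldots,x_r)=(R/f)[y_1,\ldots,y_r]$, and then push forward to $A_r$. This induces an isomorphism
\[
 K_i(R/f)/\im K_i(R)\xrightarrow{\ \sim\ }K_i(A_r)/\im K_i(R).
\]
\end{lemma}
\begin{proof}
First let $r=1$. Let $Y$ be the blow-up of $\Spec R[x]$ along the regular sequence $(x,f)$. Its exceptional divisor $\iota:E\to Y$ is a projective line bundle $q:E\to\Spec R/f$. Thomason's formula \cite{Tho93} gives
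\[
 K_i(Y)=K_i(R[x])\oplus K_i(R/f),
\]
where the second summand is embedded by $\beta\mapsto\iota_*(\OO_E(E)\otimes q^*\beta)$. Here $K_i(R[x])=K_i(R)$.

One chart of $Y$ is $\Spec A_1$, on which $E$ has equation $x=0$. The other is $\Spec R[\tau]$, with $x=\tau f$. The complement of the first chart is $D=\{\tau=0\}\simeq\Spec R$, and it lies in the regular second chart. By excision and d\'evissage, the localization sequence is
\[
 K_i(R)\xrightarrow{\ \cdot[\OO_D]\ }K_i(Y)\longrightarrow K_i(A_1)
 \longrightarrow K_{i-1}(R)\xrightarrow{\ \cdot[\OO_D]\ }K_{i-1}(Y).
\]
Since $\operatorname{div}(x)=D+E$, we have $[\OO_D]=1-[\OO(E)]=-[\OO_E(E)]$. Multiplication by $[\OO_D]$ is therefore the negative of restriction from $R$ to the summand for $R/f$. The last arrow is injective, because $K_0(R)=\Z$ and $K_{-1}(R)=0$. This proves the case $r=1$.

For $r>1$, apply that case to $R'=R[x_j,y_j:j<r]$ and $f'=f-\sum_{j<r}x_jy_j$. Here $R'/f'=A_{r-1}$ and $K_i(R')=K_i(R)$. Induction gives an isomorphism, and flat base change identifies it with the stated map.
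\end{proof}

\subsection{An obstruction to completing a row}
For a commutative ring $A$, put $\overline K_1(A)=K_1(A)/A^*$. The Koszul complex of a unimodular row $a=(a_0,\ldots,a_r)$ is an acyclic complex of based free modules. Let $\omega(a)\in\overline K_1(A)$ be its Whitehead torsion. This class is natural in $A$.

If $a_1,\ldots,a_r$ is a regular sequence, the Koszul complex is the cone of multiplication by $a_0$ on a free resolution of $A/(a_1,\ldots,a_r)$. Up to a fixed sign, $\omega(a)$ is then the pushforward of the class of the unit $a_0$ on this quotient.

\begin{lemma}\label{lem:operation}
For $r\ge1$, there is a natural additive endomorphism $\Theta$ of $\overline K_1(A)$ with the following properties.
\begin{enumerate}
\item If $a$ is the first row of $\sigma\in\GL_{r+1}(A)$, then $\omega(a)=\pm\Theta[\sigma]$.
\item For every unimodular row $a$ of length $r+1$, one has $\Theta\omega(a)=\pm r!\,\omega(a)$.
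\end{enumerate}
\end{lemma}
\begin{proof}
For $\sigma\in\GL_N(A)$ with $N\ge r+1$, set
\[
 \Theta(\sigma)=\sum_{i=0}^{r+1}(-1)^i\binom{N-i}{r+1-i}[\Lambda^i\sigma]\in K_1(A).
\]
This is a homomorphism in $\sigma$. The identity $\Lambda^i(\sigma\oplus1)=\Lambda^i\sigma\oplus\Lambda^{i-1}\sigma$ and Pascal's rule show that it is unchanged by stabilization. It therefore factors through $K_1(A)$. It sends diagonal matrices into $A^*$, so it acts on $\overline K_1(A)$.

For $N=r+1$, the formula reads $\sum_i(-1)^i[\Lambda^i\sigma]$. In the situation of (1), the maps $\Lambda^i\sigma$ identify the Koszul complex of $a$ with that of $(1,0,\ldots,0)$. The latter has zero torsion in $\overline K_1(A)$. This proves (1).

By naturality, it suffices to prove (2) for the row $x=(x_0,\ldots,x_r)$ over
\[
 U=\Z[x_0,\ldots,x_r,y_0,\ldots,y_r]/(x_0y_0+\cdots+x_ry_r-1).
\]
Apply Lemma~\ref{lem:knorrer} with $R=\Z[x_0,y_0]$ and $f=1-x_0y_0$. Since $K_1(\Z[x_0^{\pm1}])=\{\pm x_0^j\}$, the class $\omega(x)$ generates $\overline K_1(U)$. Thus $\Theta\omega(x)=d\,\omega(x)$ for some integer $d$.

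Restriction to the sphere $y_j=\overline{x_j}$ gives a homomorphism
\[
 \overline K_1(U)\longrightarrow\pi_{2r+1}(\GL(\C))=\widetilde K^0_{\mathrm{top}}(S^{2r+2})\simeq\Z .
\]
It sends $\omega(x)$ to a generator, because the Koszul complex on $\C^{r+1}$ represents the Bott class \cite{ABS64}. For a bundle $V$ of rank $N$,
\[
 \gamma^{r+1}(V-N)=\lambda^{r+1}(V-N+r)
 =(-1)^{r+1}\sum_i(-1)^i\binom{N-i}{r+1-i}[\Lambda^iV].
\]
So $\Theta$ corresponds to $\pm\gamma^{r+1}$ under the clutching construction. On $\widetilde K^0_{\mathrm{top}}(S^{2r+2})$, the operation $\gamma^{r+1}$ is multiplication by $(-1)^rr!$. Hence $d=\pm r!$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For $c\in k$, the row $a(c)=(1+cz,x_1,\ldots,x_r)$ is unimodular, since
\[
 (1+cz)(1-cz)+c^2\sum_jx_jy_j=1.
\]
Its kernel is stably free. The kernel is free exactly when $a(c)$ is the first row of an invertible matrix.

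Apply Lemma~\ref{lem:knorrer} with $R=k[z]$ and $f=z^2$. We have $K_1(k[z]/z^2)/k^*=1+kz$, and $A^*=k^*$ because $A$ is a positively graded domain. Hence $c\mapsto\omega(a(c))$ is an isomorphism $(k,+)\to\overline K_1(A)$.

Suppose that $r!=0$ in $k$ and that $a(1)$ is the first row of $\sigma\in\GL_{r+1}(A)$. Write $[\sigma]=\omega(a(c))$. Lemma~\ref{lem:operation} gives
\[
 \omega(a(1))=\pm\Theta\,\omega(a(c))=\pm r!\,\omega(a(c))=0,
\]
a contradiction.

Suppose instead that $r!\ne0$ in $k$. Then $1+z\equiv(1+z/r!)^{r!}$ modulo $z^2$, and $z^2\in(x_1,\ldots,x_r)$. Elementary operations therefore carry $a(1)$ to $((1+z/r!)^{r!},x_1,\ldots,x_r)$. By Suslin's theorem, $(a_0^{r!},a_1,\ldots,a_r)$ is the first row of an invertible matrix whenever $(a_0,\ldots,a_r)$ is unimodular \cite{Sus77}. So the kernel is free.
\end{proof}

\section{Scope and remaining cases}

No proof above depends on a machine computation. Three cases are not settled here. For an infinite Weyl group, Theorem~\ref{thm:A} covers opposite Schubert varieties, but not slices of the finite-dimensional ones. Theorem~\ref{thm:B} is proved only in characteristic zero, and its classification concerns Grassmannian divisors; for other Schubert varieties, Proposition~\ref{prop:cyclic} reduces the question to cyclic homology. Finally, we do not decide whether the stably free modules of Theorem~\ref{thm:A} are free in characteristic zero or in type~A.

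\end{document}
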